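\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\hs}{\mathsf{s}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}{Definition}

\title{Generators and relations of graded algebras of Hilbert and Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

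\begin{abstract}
We prove that the graded algebra of Hilbert--Siegel modular forms of genus $g$ on $\Gamma(N)$, $N\geq 3$, or on $\Gamma_1(N)$, $N\geq 5$, is generated in weight at most $Cg$, with relations in weight at most $2Cg$ and $p$-th syzygies in weight at most $(p+1)Cg$. The constant $C$ is absolute. In particular, one bound holds for Hilbert modular forms over all totally real fields. For Siegel modular forms we show that linear growth in $g$ is the true order of the generating weight, at every level $\Gamma(N)$ with $N\geq3$. The upper bounds extend to Shimura varieties of Hodge type.
\end{abstract}

\section*{Introduction}
Let $F$ be a totally real field of degree $d$ with ring of integers $\CO$, and let $\CH_g$ be the Siegel upper half-space of genus $g$. An arithmetic subgroup $\Gamma$ of $\Sp_{2g}(F)$ acts on $\CH_g^d$ through the real embeddings $\sigma$ of $F$. We write $M_m(\Gamma)$ for the space of holomorphic functions satisfying
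\[ f(\gamma Z)=\prod_\sigma\det(c_\sigma Z_\sigma+d_\sigma)^m f(Z),\qquad \gamma=\begin{pmatrix}a_\sigma&b_\sigma\\c_\sigma&d_\sigma\end{pmatrix}_\sigma\in\Gamma, \]
and holomorphic at the cusps if $g=d=1$. These are Hilbert modular forms when $g=1$ and Siegel modular forms when $d=1$. The groups $\Gamma(N)$ and $\Gamma_1(N)$ consist of the elements of $\Sp_{2g}(\CO)$ congruent modulo the integer $N$ to $1$ and to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ respectively.

The algebra $M(\Gamma)=\bigoplus_{m\geq0}M_m(\Gamma)$ is finitely generated \cite{BB}. A minimal set of homogeneous generators presents it as a quotient of a weighted polynomial ring $A$. The largest weight in this set is the \emph{generating weight}. We say that the \emph{$p$-th syzygies are generated in weight at most $w$} if $\Tor_p^A(M(\Gamma),\CC)$ vanishes in weights above $w$. For $p=1$ this is a bound on the generators of the ideal of relations.

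For $g=d=1$, Rustom \cite{R1,R2} proved that $M(\Gamma_1(N))$, $N\geq5$, with weight one omitted, has generators in weight at most $3$ and relations in weight at most $6$, even over $\ZZ[\frac1N]$. Voight and Zureick-Brown \cite{VZB} treated general Fuchsian groups of finite covolume. Both arguments use multiplication theorems special to curves. In higher dimension, presentations have been found in individual cases, for example in \cite{Ig,Ts,Wi}. Williams \cite{Wi} asks for a uniform bound over real quadratic fields in level one, and observes that the results for curves do not apply in an obvious way.

General results on log canonical pairs, such as \cite{Fu}, can be combined with Castelnuovo--Mumford regularity \cite{Mu} to give bounds in terms of the dimension $n=dg(g+1)/2$. The regularity argument alone costs a factor of about $n$. Syzygies have also been studied for compact ball quotients by Hwang and To \cite{HT}, and in towers of compact quotients by Sung \cite{Su}, using the injectivity radius. We know of no earlier bound for $M(\Gamma)$ that is independent of $d$ or linear in $g$. Our main result is a bound with both properties:\\

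\textbf{Theorem \ref{main}.} \textit{There is an absolute constant $C$ with the following property. Let $F$ be any totally real field, let $g\geq1$, and let $\Gamma$ have finite index in $\Gamma(N)$ with $N\geq3$, or in $\Gamma_1(N)$ with $N\geq5$. Then $M(\Gamma)$ is generated in weight at most $Cg$, its ideal of relations is generated in weight at most $2Cg$, and its $p$-th syzygies are generated in weight at most $(p+1)Cg$ for every $p\geq 1$.}\\

Theorem \ref{hodge} extends this to Shimura varieties of Hodge type. The dependence on $g$ cannot be improved:\\

\textbf{Theorem \ref{lower}.} \textit{Let $F=\QQ$ and $N\geq1$. Every set of homogeneous generators of $M(\Gamma(N))$ contains a form of weight $m$ for each positive multiple $m$ of $4$ with $m\leq g/2$.}\\

Thus for $N\geq3$ the generating weight of the Siegel modular forms on $\Gamma(N)$ lies between $g/2-4$ and $Cg$. Some hypothesis on the level is necessary (Remark \ref{levelone}). The constant $C$ is effective but very large. We obtain nothing over $\ZZ[\frac1N]$, and we do not settle the question of Williams.

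The proof has three parts. In Section 1 we attach to each point of $\CH_g^d$ a Poincar\'e--Eisenstein series which is dominated at that point by a single term. The congruence condition forces every other term to be exponentially small in the \emph{rank} of its difference from the main term. In Section 2 we show that each such term can be absorbed at a cost which is also exponential in this rank, with no loss coming from the dimension $n$. This produces an identity $\sum E_if_i=1$, where the $E_i$ are modular forms of weight $O(g)$ and the $f_i$ are holomorphic functions with growth exponent $O(g)$. In Section 3 we deduce from this identity the vanishing of Koszul homology, and then the theorems.

Several tools are borrowed. The reduction theory is that of Stuhler and Grayson \cite{St,Gr}. The expansion in reproducing kernels is in the spirit of Coifman and Rochberg \cite{CR}, and the space $\mathcal R$ of Section 2 corresponds to the first nonzero point of the Wallach set \cite{FK}. The use of the Koszul complex for functions with growth conditions goes back to H\"ormander \cite{Ho}.

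\subsection*{Notation, definitions and conventions}
The constants $C,C_1,C_2,C_3$ are absolute. Constants implied by $\ll$ may depend on the field, the genus, the group and the weights. They do not affect the bounds in the theorems.

The Cayley transform identifies $\CH_g^d$ with the domain $D$ of tuples $Z=(Z_\sigma)$ of complex symmetric $g\times g$ matrices of operator norm less than $1$. We regard $Z$ as a block diagonal matrix of size $gd$, and put
\[ h(Z,X)=\det(1-Z\bar X),\qquad h(Z)=h(Z,Z). \]
The group $G=\Sp_{2g}(\RR)^d$ acts on the closure $\bar D$, with a nowhere vanishing factor of automorphy $J$ such that
\begin{equation}\label{cov} h(\gamma Z,\gamma X)\,J(\gamma,Z)\,\overline{J(\gamma,X)}=h(Z,X). \end{equation}
We write $(f|_m\gamma)(Z)=J(\gamma,Z)^{-m}f(\gamma Z)$, and $\|f\|_m=|f|\,h^{m/2}$ for the invariant pointwise norm. Modular forms are the $\Gamma$-invariant holomorphic functions bounded by a multiple of a power of $1/h$. The ideal of cusp forms is $S(\Gamma)=\bigoplus S_m(\Gamma)$.

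Weyl's inequalities between eigenvalues and singular values give
\begin{equation}\label{hbound} 2^{-gd}h(Z)\leq|h(Z,X)|\leq2^{gd}\qquad(Z\in D,\ X\in\bar D). \end{equation}
The function $\Delta(Z,X)=|h(Z,X)|^2/(h(Z)h(X))$ on $D\times D$ is $G$-invariant, and $\Delta(Z,0)=1/h(Z)$. Taking $X'=0$ shows that
\begin{equation}\label{tri} \Delta(Z,X)\ll\Delta(Z,X')\Delta(X',X). \end{equation}
Let $\mu$ be the invariant measure, equal to $h^{-g-1}$ times Lebesgue measure. Then $\int h^s\,d\mu<\infty$ for $s\geq g+1$. For $m\geq2g+2$ and a suitable constant $c_m$, the Bergman projection
\[ \Pi f(Z)=c_m\int_Df(X)\,h(Z,X)^{-m}h(X)^m\,d\mu(X) \]
commutes with $G$. It fixes every holomorphic $f$ for which $\|f\|_m$ is bounded or integrable.

A point of $\bar D$ is also a tuple of complex Lagrangian subspaces of $\CC^{2g}$, the graphs of its blocks. Thus $\rank(\xi-\eta)=\sum_\sigma(g-\dim(\xi_\sigma\cap\eta_\sigma))$, and this rank is $G$-invariant.

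Finally, for $0<\delta\leq1$ we have
\begin{equation}\label{cosh} s\leq\delta+\frac3\delta\log\cosh s\qquad(s\geq0), \end{equation}
because $s^{-1}\log\cosh s$ is increasing and $\log\cosh\delta\geq\delta^2/3$.

\section{Poincar\'e--Eisenstein series}
In Sections 1 and 2 we fix a fractional ideal $\mathfrak a$ and an element $q\in\CO$ such that $q^2$ is a rational integer at least $5$. All conjugates of $q$ have the same absolute value $|q|\geq\sqrt5$. Put
\[ V=F^{2g},\qquad\Lambda=\CO^g\oplus\mathfrak a^{\oplus g},\qquad\Gamma_q=\{\gamma\in\Sp_{2g}(F):(\gamma-1)\Lambda\subset q\Lambda\}. \]
Subspaces of $V$ are always $F$-subspaces.

\subsection{Euclidean lattices}
A \emph{metric} on a finite-dimensional $F$-vector space $Y$ is a family of positive definite quadratic forms on the spaces $Y\otimes_\sigma\RR$. Given a metric and an $\CO$-lattice $\Lambda_Y\subset Y$, define the logarithmic covolume
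\[ v(Y)=\sum_\sigma\log\|y_1\wedge\dots\wedge y_r\|_\sigma-\log\Big[\Lambda_Y:\sum\CO y_i\Big], \]
where $y_1,\dots,y_r\in\Lambda_Y$ is any basis of $Y$. Subquotients carry induced lattices and metrics, and $v$ is additive in exact sequences. The \emph{slope} of $Y\neq 0$ is $v(Y)/(d\dim Y)$. We call $Y$ \emph{semistable} if no subspace has smaller slope.

We use three standard facts \cite{St,Gr,Bo}. Only finitely many subspaces have $v$ below a given bound. Every $Y$ has a Harder--Narasimhan filtration, whose graded pieces are semistable with increasing slopes. If a map $f:Y\to Y'$ respects the lattices and has rank $r$, then
\begin{equation}\label{slope} v(f(Y))\leq v(Y)-v(\ker f)+\sum_\sigma\log\|{\textstyle\bigwedge^r}f_\sigma\|. \end{equation}
Applied to $Y_1\to Y/Y_2$, this gives $v(Y_1\cap Y_2)+v(Y_1+Y_2)\leq v(Y_1)+v(Y_2)$.

\begin{lem}\label{zero}
Suppose that $Y$ has a filtration with semistable pieces of slope $\leq0$, and that $Y'$ has one with semistable pieces of slope $\geq0$. A map $Y\to Y'$ which respects the lattices and has norm less than $1$ at every real place is zero.
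\end{lem}
\begin{proof}
By induction on the lengths of the filtrations, we may assume both spaces semistable. A nonzero map $f$ would then have $v(f(Y))\geq0\geq v(Y/\ker f)$, contradicting \eqref{slope}.
\end{proof}

For two metrics on the same space, put
\[ \Psi(P,Q)=\sum_\sigma\Big(\log\det\tfrac{P_\sigma+Q_\sigma}2-\tfrac12\log\det P_\sigma-\tfrac12\log\det Q_\sigma\Big). \]
An eigenvalue $e^{2s}$ of $Q_\sigma$ relative to $P_\sigma$ contributes $\log\cosh s\geq 0$. We call two metrics \emph{close} if at each place their norms differ by a factor of at most $1.1$. In the next lemma it matters that the exponent is linear in $g$.

\begin{lem}\label{cover}
Let $Q_0$ be a metric on a space of dimension at most $2g$, and let $T\geq0$. The metrics $Q$ with $\Psi(Q_0,Q)\leq T$ can be divided into at most $2^de^{C_1gT}$ classes, each consisting of pairwise close metrics.
\end{lem}
\begin{proof}
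For each positive definite form, fix a $\frac14$-net in its unit sphere with at most $9^{2g}$ elements. We approximate $Q$ by a metric $P$, starting from $P=Q_0$ and treating the places in order.

Suppose that $P_\sigma/1.1\leq Q_\sigma\leq1.1P_\sigma$ fails. Choose coordinates with $P_\sigma=1$, and let $B=(1+Q_\sigma)^{-1}-\frac12$. Then $\|B\|>\frac1{42}$, so some $u$ in the net has $|u^tBu|>\frac1{84}$. Replace $P_\sigma$ by $1+\tau uu^t$, where $\tau=\pm\frac1{84}$ has sign opposite to $u^tBu$. This changes $\Psi(P,Q)$ by
\[ \log\big(1+\tfrac\tau2+\tau u^tBu\big)-\tfrac12\log(1+\tau)\leq\tau u^tBu+\tfrac{\tau^2}2\leq-\tfrac{\tau^2}2. \]
So the process stops after at most $T'=2\cdot84^2\,T$ steps in all. There are at most $2^{T'+d}$ choices for the numbers of steps at the $d$ places, and at most $2\cdot9^{2g}$ choices at each step. Two metrics $Q$ which lead to the same final $P$ are close.
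\end{proof}

\subsection{The series attached to a point}
A point $Z$ of $\CH_g^d\cong D$ defines a metric on $V$,
\[ Q_Z(x,y)=c\,\big((\im Z)^{-1}[x-(\re Z)y]+(\im Z)[y]\big), \]
where $B[x]=x^tBx$. It satisfies $Q_{\gamma Z}\circ\gamma=Q_Z$. We write $v_Z$ for the corresponding function on subspaces, and $\bar Q_Z$ for the metric induced on a subquotient. The constant $c>0$ is chosen so that $v_Z(V)=0$; it does not depend on $Z$. Since the symplectic pairing $\Lambda\times\Lambda\to\mathfrak a$ is perfect, duality gives $v_Z(Y^\perp)=v_Z(Y)$.

Fix $W\in D$. Let $Y$ minimize $v_W$, and put $U=Y\cap Y^\perp$. Then $U^\perp=Y+Y^\perp$, so $2v_W(U)\leq2v_W(Y)$. Thus $U$ is isotropic and
\begin{equation}\label{min} v_W(U)=v_W(U^\perp)=\min v_W\leq0. \end{equation}
In particular $U^\perp/U$ is zero or semistable of slope $0$. Let $\xi\in\bar D$ be the tuple of Lagrangians $U_\CC+(W\cap U^\perp_\CC)$, and set
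\[ \Gamma_\xi=\{\gamma\in\Gamma_q:(\gamma-1)U^\perp\subset U\}. \]

For an even integer $k>0$, let $e_W$ be the positive multiple of $h(\cdot,\xi)^{-k}$ with $\|e_W\|_k(W)=1$. To describe it on $\CH_g^d$, choose a symplectic basis in which $U$ is spanned by the last $\dim U$ of the first $g$ vectors. Then $e_W$ is a multiple of $\prod_\sigma\det(Z'_\sigma-\bar W'_\sigma)^{-k}$, where the prime denotes the upper left block of size $g-\dim U$. This shows that $\Gamma_\xi$ fixes $e_W$.

In these coordinates $\exp(-2v_Z(U))$ is proportional to $\prod_\sigma\det\im Z_\sigma/\det\im Z'_\sigma$, and the metric induced on $U^\perp/U$ is $Q_{Z'}$. It follows that for $\gamma\in\Gamma_q$,
\begin{equation}\label{height}
\begin{gathered}
\big\|e_W|_k\gamma^{-1}\big\|_k(Z)=e^{-kt_Z(\gamma)},\\
t_Z(\gamma)=v_Z(\gamma U)-v_W(U)+\tfrac12\Psi(\bar Q_Z,\bar Q_{\gamma W}),
\end{gathered}
\end{equation}
where the two metrics are taken on $\gamma U^\perp/\gamma U$. By \eqref{cov}, the function $e_W|_k\gamma^{-1}$ is a multiple of $h(\cdot,\gamma\xi)^{-k}$. The series we need is
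\[ E_W=\sum_{\gamma\in\Gamma_q/\Gamma_\xi}e_W|_k\gamma^{-1}. \]

\begin{lem}\label{gap}
If $\gamma\in\Gamma_q\setminus\Gamma_\xi$, then $1000\,t_W(\gamma)\geq\max\{d,\rank(\gamma\xi-\xi)\}$.
\end{lem}
\begin{proof}
Write $v=v_W$ and $U'=\gamma U$, and let $j=\dim\big((U+U')/U\big)$. Since $\gamma\equiv1\pmod q$, the natural map $U'\to V/U$ still respects the lattices after division by $q$. By \eqref{slope} and \eqref{min},
\begin{equation}\label{sum} v(U+U')\leq v(U')-dj\log|q|. \end{equation}

Next let $r$ be the rank of the lattice map
\[ f=(\gamma-1)/q:U^\perp\to V/(U+U'). \]
The singular values of the symplectic map $U^\perp/U\to U'^\perp/U'$ induced by $\gamma$ come in pairs $e^{\pm s_{\sigma,i}}$, with $s_{\sigma,1}\geq s_{\sigma,2}\geq\dots\geq0$. We extend these sequences by zeros. Then
\[ t_W(\gamma)=v(U')-v(U)+\sum_{\sigma,i}\log\cosh s_{\sigma,i}. \]
The map $\gamma:U^\perp\to V/(U+U')$ is the composite of this symplectic map with maps of norm at most $1$. So the $i$-th singular value of $f_\sigma$ is at most $2e^{s_{\sigma,i}}/|q|$.

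By \eqref{min} we have $v(\ker f)\geq v(U^\perp)$, and $v(f(U^\perp))\geq v(U)-v(U+U')$. Hence \eqref{slope} and \eqref{sum} give
\[ d(j+r)\log|q|\leq v(U')-v(U)+dr\log2+\sum_\sigma\sum_{i\leq r}s_{\sigma,i}. \]
Apply \eqref{cosh} with $\delta=\frac1{20}$. As $\log(\sqrt5/2)-\frac1{20}>0.06$, we obtain
\[ 0.06\,d(j+r)\leq60\,t_W(\gamma). \]

The map $\gamma-1:U^\perp\to V/U$ is nonzero and has rank at most $j+r$. So $j+r\geq1$. At each place, $U_\CC\subset\xi_\sigma\subset U^\perp_\CC$, and a vector of $\xi_\sigma$ killed by this map is sent into $\xi_\sigma$ by $\gamma$. Hence $\rank(\gamma\xi-\xi)\leq d(j+r)$.
\end{proof}

\begin{lem}\label{count}
Let $Z\in D$ and $\epsilon=\min v_Z-\min v_W$. Then $t_Z\geq\epsilon$. For $T\geq0$, at most $4^de^{4C_1gT}$ cosets $\gamma\Gamma_\xi$ satisfy $t_Z(\gamma)\leq\epsilon+T$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{height}. The cosets in question satisfy
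\[ v_Z(\gamma U)-\min v_Z\leq T,\qquad\Psi(\bar Q_Z,\bar Q_{\gamma W})\leq2T. \]

We first count the subspaces $U'=\gamma U$. The Harder--Narasimhan filtrations of $U'$ and $V/U'$ for $Q_Z$ form a flag in $V$. Split it orthogonally at each place. Rescale the metric on each piece of $U'$ of positive slope, and on each piece of $V/U'$ of negative slope, so that its slope becomes $0$. Call the new metric $Q(U')$.

A rescaled piece $Y$ contributes at most $|v_Z(Y)|$ to $\Psi(Q_Z,Q(U'))$. The rescaled pieces make up $U'/Y_1$ and $Y_2/U'$ for some $Y_1\subset U'\subset Y_2$. Therefore
\[ \Psi(Q_Z,Q(U'))\leq2v_Z(U')-v_Z(Y_1)-v_Z(Y_2)\leq2T. \]
Suppose that $Q(U')$ and $Q(U'')$ are close. The natural map $U'\to V/U''$, divided by $q$, respects the lattices. It has norm at most $1.1/|q|<1$ when the source carries $Q(U')$ and the target carries $Q(U'')$. It vanishes by Lemma \ref{zero}, so $U'=U''$. By Lemma \ref{cover} there are at most $2^de^{2C_1gT}$ subspaces $U'$.

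Now fix $U'$. Suppose that $\gamma U=\gamma'U=U'$, and that $\bar Q_{\gamma W}$ and $\bar Q_{\gamma'W}$ are close. For the semistable metric $\bar Q_{\gamma W}$ on $U'^\perp/U'$, the endomorphism $(\gamma'\gamma^{-1}-1)/q$ has norm at most $2.1/|q|<1$. It vanishes by Lemma \ref{zero}, so $\gamma\Gamma_\xi=\gamma'\Gamma_\xi$. A second application of Lemma \ref{cover} finishes the count.
\end{proof}

\begin{cor}\label{series}
Let $k\geq C_2g$ be even. Then for all $W\in D$,
\[ \sum_{\gamma\Gamma_\xi\neq\Gamma_\xi}e^{-kt_W(\gamma)/2}\leq\tfrac12. \]
Moreover, the $E_W$ form a bounded subset of the finite-dimensional space $M_k(\Gamma_q)$.
\end{cor}
\begin{proof}
Let $T=d/1000$. By Lemmas \ref{gap} and \ref{count}, the sum is at most
\[ \sum_{j\geq1}4^de^{4C_1g(j+1)T-kjT/2}. \]
For large $C_2$ this is at most $\sum_{j\geq1}3^{-j}=\frac12$.

Next apply Lemma \ref{count} at $Z=0$, where $\epsilon\geq\min v_0$ by \eqref{min}. It shows that $\sum e^{-kt_0(\gamma)}$ is bounded independently of $W$. We have $E_W=\sum c_\gamma h(\cdot,\gamma\xi)^{-k}$ with $|c_\gamma|=e^{-kt_0(\gamma)}$. By \eqref{hbound} this series converges locally uniformly, and $|E_W|\ll h^{-k}$ uniformly in $W$.
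\end{proof}

\section{A B\'ezout identity}
\begin{defn}
A B\'ezout system of type $(k,a)$ for $\Gamma$ consists of finitely many forms $E_i\in M_k(\Gamma)$ and holomorphic functions $f_i$ on $D$ such that
\[ \sum E_if_i=1,\qquad\|E_i\|_k\ll h^{-a},\qquad\|f_i\|_{-k}\ll h^{-a}. \]
\end{defn}
By \eqref{tri}, these growth conditions do not depend on the choice of origin in $D$. Our aim is to find such a system with $k$ and $a$ of size $O(g)$.

Given $k$, put
\[ \ell=10^6k,\qquad b_X=h(X)^{\ell/2}h(\cdot,X)^{-\ell}\quad(X\in D). \]
Let $\CK$ be the closed convex hull, for locally uniform convergence, of the functions $\varphi b_X$, where $X\in D$ and $\varphi$ is holomorphic with $|\varphi|\leq1$. Every $f\in\CK$ has $\|f\|_\ell\leq1$, so $\CK$ is compact. It is stable under the weight $\ell$ action of $G$, and under multiplication by the functions $\varphi$.

\begin{prop}\label{rank}
Let $k\geq C_3g$, let $\xi,\eta\in\bar D$, and put
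\[ R=\rank(\xi-\eta),\qquad u=\big(h(\cdot,\xi)/h(\cdot,\eta)\big)^k. \]
Then $ub_X\in|u(X)|\,e^{kR/2000}\,\CK$ for every $X\in D$.
\end{prop}
\begin{proof}
Since $\CK$ is closed, we may multiply $\xi$ and $\eta$ by a scalar tending to $1$, and so assume that they lie in $D$. We use induction on $R$, the case $R=0$ being trivial. By \eqref{cov} we may assume $X=0$. Then $b_X=1$ and $u(X)=1$.

There is a point $\zeta\in D$ with $\rank(\xi-\zeta)=1$ and $\rank(\zeta-\eta)=R-1$. Indeed, an element of $G$ takes $\xi$ to $0$ and $\eta$ to a diagonal matrix, and for such a pair the claim is clear. Write $u=u_1u_2$ with
\[ u_1=\big(h(\cdot,\xi)/h(\cdot,\zeta)\big)^k,\qquad u_2=\big(h(\cdot,\zeta)/h(\cdot,\eta)\big)^k. \]
The points $\xi$ and $\zeta$ differ at one place $\sigma$, and $u_1$ depends only on $Z_\sigma$. Let $h_\sigma$ be the corresponding factor of $h$, and set
\[ \varphi=h_\sigma(\cdot,\zeta)^{1/2},\qquad w=u_1/\varphi. \]
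Then $|\varphi|\leq2^{g/2}$. We will express $w$ using only kernels $b_X$ with $X$ of rank one. In Steps 1 and 2 we work at the single place $\sigma$.

\emph{Step 1: an integral representation of $w$.} Let $\mathcal R$ be the space of holomorphic functions whose homogeneous part of degree $j$ lies, for each $j$, in the span of the polynomials $(a^tZa)^j$, $a\in\CC^g$. It is closed under locally uniform limits. For a point $\zeta'$ of the domain, write $\bar\zeta'=BB^t$ with $\|B\|<1$. Then
\[ h_\sigma(Z,\zeta')^{-1/2}=\pi^{-g/2}\int_{\RR^g}e^{-x^tx+(Bx)^tZ(Bx)}\,dx, \]
so this function lies in $\mathcal R$.

Since $\xi-\zeta$ has rank one, for real $t$ we have
\[ h_\sigma(Z,\zeta+t(\xi-\zeta))=h_\sigma(Z,\zeta)\,(1+ty(Z)) \]
with a holomorphic function $y$. Raising to the power $-\frac12$ and differentiating at $t=0$ shows that $y^j/\varphi\in\mathcal R$ for all $j$. Hence $w=(1+y)^k/\varphi\in\mathcal R$.

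Let $d\lambda$ be the invariant probability measure on the unit sphere $\Sigma\subset\CC^g$. The homogeneous parts of $w$ satisfy
\[ w_j(Z)=\binom{2j+g-1}{g-1}\int_\Sigma w_j(\lambda\lambda^t)\,(\bar\lambda^tZ\bar\lambda)^j\,d\lambda. \]
It suffices to check this for $(a^tZa)^j$, where it is the reproducing formula on $\Sigma$ for homogeneous polynomials of degree $2j$ in $a$. As $w$ is holomorphic near the closed domain, we may sum over $j$. This gives
\[ w(Z)=\int_\Sigma\psi_\lambda(\bar\lambda^tZ\bar\lambda)\,d\lambda,\qquad\psi_\lambda(z^2)=\frac1{(g-1)!}\,\frac{d^{g-1}}{dz^{g-1}}\big(z^{g-1}w(z^2\lambda\lambda^t)\big). \]
Now apply to $\psi_\lambda$ the weight $\ell$ reproducing formula of the unit disc. Since $h_\sigma(Z,x\lambda\lambda^t)=1-\bar x\,\bar\lambda^tZ\bar\lambda$, we get
\begin{equation}\label{rep} w=\frac{\ell-1}\pi\int_\Sigma\int_{|x|<1}\psi_\lambda(x)\,(1-|x|^2)^{\ell/2-2}\,b_{x\lambda\lambda^t}\,d^2x\,d\lambda. \end{equation}

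\emph{Step 2: a bound for $\psi_\lambda$.} Put $\rho(x)=(1+|x|)/(1-|x|)$ and $\delta=1/48000$. We have
\[ w(x\lambda\lambda^t)=(1-\alpha x)^k(1-\beta x)^{-k-1/2} \]
with $|\alpha|,|\beta|<1$, and this is bounded by $\rho(x)^{k+1}$. If $|z'-z|\leq\delta(1-|z|)$, then $|z'|^2\leq\delta+(1-\delta)|z|^2$, and so $\rho(z'^2)\leq\rho(\delta)\rho(z^2)$. Also $(1-|z|)^{-1}\leq2\rho(z^2)$, and $\rho(\delta)^{k+1}\leq e^{6k\delta}$. Cauchy's estimate now gives
\begin{equation}\label{psi} |\psi_\lambda(x)|\leq(2/\delta)^ge^{6k\delta}\rho(x)^{k+g}. \end{equation}

\emph{Step 3: the induction.} Regard $X=x\lambda\lambda^t$ as a point of $D$ which is zero at the other places. As $X$ has rank at most one, $|u_2(X)|\leq\rho(x)^k$. By induction,
\[ u_2b_X\in\rho(x)^ke^{k(R-1)/2000}\,\CK. \]
Multiply \eqref{rep} by $\varphi u_2$, and use \eqref{psi} and $g\leq k$. We find $u\in\theta\,e^{k(R-1)/2000}\,\CK$, where
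\[ \theta=\ell\,(3/\delta)^ge^{6k\delta}\sup_{|x|<1}\rho(x)^{3k}(1-|x|^2)^{\ell/2-2}. \]
With $|x|=\tanh s$, the expression in the supremum is $e^{6ks}(\cosh s)^{4-\ell}$. Since $\ell-4\geq18k/\delta$, it is at most $e^{6k\delta}$ by \eqref{cosh}. Thus
\[ \theta\leq10^6k\,(3/\delta)^ge^{k/4000}, \]
which is at most $e^{k/2000}$ for all $k\geq C_3g$ if $C_3$ is large enough.
\end{proof}

\begin{thm}\label{bezout}
For every even $k\geq\max\{C_2,C_3\}\,g$, the group $\Gamma_q$ has a B\'ezout system of type $(k,10^6k)$.
\end{thm}
\begin{proof}
Fix $W\in D$, and let $\xi$ be as in Section 1. The function $u_\gamma=(e_W|_k\gamma^{-1})/e_W$ is a constant multiple of $(h(\cdot,\xi)/h(\cdot,\gamma\xi))^k$, and $|u_\gamma(W)|=e^{-kt_W(\gamma)}$. For $\gamma\notin\Gamma_\xi$, Proposition \ref{rank} and Lemma \ref{gap} give
\[ u_\gamma b_W\in e^{-kt_W(\gamma)/2}\,\CK. \]
Summing and using Corollary \ref{series}, we obtain
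\begin{equation}\label{half} b_W-E_W\,\frac{b_W}{e_W}\in\tfrac12\CK. \end{equation}
Moving $W$ to the origin and using \eqref{hbound} shows that $\|b_W/e_W\|_{\ell-k}\leq2^{gdk}$.

Choose among the $E_W$ a basis $(E_i)$ of their span. By Corollary \ref{series}, the coordinates of the $E_W$ in this basis are bounded. So there is a number $K$ such that every function $E_Wb_W/e_W$ lies in
\[ \CI=\Big\{\sum E_if_i:f_i\text{ holomorphic},\ \|f_i\|_{\ell-k}\leq K\Big\}. \]
The set $\CI+\frac12\CK$ is compact, convex, and stable under multiplication by holomorphic functions bounded by $1$. By \eqref{half} it contains every $b_W$. Hence $\CK\subset\CI+\frac12\CK$. Iterating gives $\CK\subset2\CI+2^{-j}\CK$ for all $j$, and so $\CK\subset2\CI$.

In particular $1=b_0=\sum E_if_i$, with $\|f_i\|_{-k}\ll h^{-\ell/2}$. We saw in the proof of Corollary \ref{series} that $\|E_i\|_k\ll h^{-k/2}$.
\end{proof}

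\begin{cor}\label{levels}
The groups $\Gamma(N)$ with $N\geq3$, and $\Gamma_1(N)$ with $N\geq5$, are neat. Each has a B\'ezout system of type $(k,a)$, where $k$ is even and $k,a$ are bounded by an absolute multiple of $g$.
\end{cor}
\begin{proof}
For $\Gamma(N)$, take $\mathfrak a=\CO$ and $q=N$. For $\Gamma_1(N)$, work over the totally real field $F'=F(\sqrt N)$, with $q=\sqrt N$ and $\mathfrak a=q\CO_{F'}$. Then $\Gamma_1(N)\subset\Gamma_q$. Restricting a B\'ezout system to the diagonally embedded $D$ multiplies its type by $[F':F]\leq2$.

In both cases the eigenvalues of a group element, at all places, are units congruent to $1$ modulo $q$. A root of unity congruent to $1$ modulo $q$ equals $1$, because $|q|>2$. So the groups are neat.
\end{proof}

\section{Generators and relations}
For a sequence $E=(E_1,\dots,E_\nu)$ in $M_k(\Gamma)$ and a graded $M(\Gamma)$-module $L$, let $H_p(E;L)$ be the Koszul homology. Its weight $m$ part is the homology of the complex $\bigwedge^p\CC^\nu\otimes L_{m-pk}$, whose differential $\dd$ is contraction with $E$.

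\subsection{Cusp forms}
\begin{prop}\label{cusp}
Let $\Gamma$ be a neat arithmetic group with a B\'ezout system $(E_i,f_i)$ of type $(k,a)$. Put $m_0=k+4a+2g+2$. Then $H_p(E;S(\Gamma))$ vanishes in all weights $m\geq(p+1)m_0$.
\end{prop}
\begin{proof}
We resolve the cusp forms by functions on $D$, where the B\'ezout identity makes the Koszul complex exact.

Let $l\geq0$, $b\geq0$ and $w\geq2b+2g+2$. Define $\mathcal C_l(w,b)$ to be the space of families $c=(c_{\gamma_0,\dots,\gamma_l})$ of holomorphic functions, indexed by $\Gamma^{l+1}$, such that $c_{\gamma\gamma_0,\dots,\gamma\gamma_l}|_w\gamma=c_{\gamma_0,\dots,\gamma_l}$ for all $\gamma\in\Gamma$ and
\[ \int_{\Gamma\backslash D}\ \sum_{\gamma_0,\dots,\gamma_l}\|c_{\gamma_0,\dots,\gamma_l}\|_w(Z)\,\max_i\Delta(Z,\gamma_i0)^b\,d\mu(Z)<\infty. \]
Put $\mathcal C_{-1}(w,b)=S_w(\Gamma)$. Let $\partial=\sum(-1)^i\partial_i:\mathcal C_l\to\mathcal C_{l-1}$, where $\partial_i$ sums over the index $\gamma_i$. For $l=0$ this is the Poincar\'e series of the integrable holomorphic function $c_1$, which is a cusp form. We have $\partial^2=0$.

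Choose a measurable fundamental set $\mathcal F$ whose points $X$ satisfy $\Delta(X,0)\leq\Delta(X,\gamma0)$ for all $\gamma\in\Gamma$. Define
\[ (\hs c)_{\gamma,\gamma_0,\dots,\gamma_l}=\Pi\big(1_{\gamma\mathcal F}\,c_{\gamma_0,\dots,\gamma_l}\big). \]
We claim that $\hs$ maps $\mathcal C_l(w,b)$ to $\mathcal C_{l+1}(w,b)$. In the invariant norms, the kernel of $\Pi$ has size $c_w\Delta(Z,X)^{-w/2}$. For $l\geq0$ and $X\in\gamma\mathcal F$, inequality \eqref{tri} gives
\[ \max\big\{\Delta(Z,\gamma0),\max_i\Delta(Z,\gamma_i0)\big\}\ll\Delta(Z,X)\max_i\Delta(X,\gamma_i0). \]
The claim follows because $\int\Delta(Z,X)^{b-w/2}d\mu(Z)$ is finite and independent of $X$. For $l=-1$ we also use that $\int_{\mathcal F}\|c\|_w\,h^{-b}d\mu<\infty$, by the rapid decrease of cusp forms. Since $\Pi$ fixes each component of $c$, we have $\partial\hs+\hs\partial=1$, with $\partial=0$ on $\mathcal C_{-1}$.

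Now fix $m\geq(p+1)m_0$, and consider the spaces
\[ K_{j,l}(b)={\textstyle\bigwedge^j}\CC^\nu\otimes\mathcal C_l(m-jk,b),\qquad0\leq j\leq p+1,\quad0\leq b\leq(2p+2)a. \]
The required inequality $m-jk\geq2b+2g+2$ holds in this range. The Koszul differential $\dd$ commutes with $\partial$. For $l\geq0$, let $\kappa$ act on the component $(\gamma_0,\dots,\gamma_l)$ by exterior multiplication with the vector $(f_i|_{-k}\gamma_0^{-1})_i$. Since the $E_i$ are modular, $\sum E_i\,(f_i|_{-k}\gamma_0^{-1})=1$. Thus $\dd\kappa+\kappa\dd=1$. The norms of $E_i$ and of $f_i|_{-k}\gamma_0^{-1}$ are $\ll\Delta(\cdot,\gamma_00)^a$. So $\dd$ and $\kappa$ each lower $b$ by at most $a$.

Let $x\in K_{p,-1}$ satisfy $\dd x=0$. Starting with $b=(2p+2)a$, put
\[ x_0=\hs x,\qquad x_l=\hs\,\dd x_{l-1}\in K_{p-l,l}\quad(1\leq l\leq p). \]
Then $\partial x_0=x$, and by induction $\partial x_l=\dd x_{l-1}$. Also $\dd x_p=0$. Next put
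\[ y_{p+1}=0,\qquad y_l=\kappa(x_l-\partial y_{l+1})\in K_{p-l+1,l}\quad(l=p,\dots,0). \]
By descending induction, $x_l-\partial y_{l+1}$ is killed by $\dd$, and hence equals $\dd y_l$. The construction lowers $b$ by at most $(2p+1)a$, so all these elements are defined. Finally $x=\partial x_0=\dd(\partial y_0)$, and the coefficients of $\partial y_0$ are cusp forms.
\end{proof}

\subsection{The boundary}
Let $\Gamma$ be a neat arithmetic group, and let $U\subset V$ be isotropic of dimension $s$. The rational boundary component $D_U\subset\bar D$ is the domain of genus $g-s$ attached to $U^\perp/U$. The stabilizer of $U$ in $\Gamma$ acts on it through a neat arithmetic group $\Gamma_U$. After a change of basis in $\Sp_{2g}(F)$, the boundary value of a modular form is
\[ \Phi_Uf(\tau)=\lim_{\im z\to\infty}f(\tau,z),\qquad f(\tau,z)=f\begin{pmatrix}\tau&0\\0&z1_s\end{pmatrix}, \]
where $\tau\in\CH_{g-s}^d$ and $z\in\CH_1$. By neatness, the determinant of an element of the stabilizer acting on $U$ has norm $1$. So $\Phi_U$ is a homomorphism $M(\Gamma)\to M(\Gamma_U)$.

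When $s=g$, the domain $D_U$ is a point, and we take $M(\Gamma_U)=S(\Gamma_U)$ to be a polynomial ring in one variable of weight $1$. Proposition \ref{cusp} is then immediate, since some $E_i$ is nonzero.

\begin{lem}\label{descend}
If the forms $E_i$ belong to a B\'ezout system of type $(k,a)$ for $\Gamma$, then the forms $\Phi_UE_i$ belong to one of the same type for $\Gamma_U$.
\end{lem}
\begin{proof}
The functions $E_i(\tau,z)$ have a common period $r>0$ in $z$, and $\Phi_UE_i$ is the constant Fourier coefficient. So it has the required growth in $\tau$. For fixed $\tau$ and $\im z\geq1$,
\[ E_i(\tau,z)-\Phi_UE_i(\tau)=O(e^{-2\pi\im z/r}). \]
In the same range, $f_i(\tau,z)$ satisfies the required bound in $\tau$ up to a fixed power of $|z|$.

Let $\phi$ be the Fourier transform of a smooth function supported in $[-\frac1{2r},\frac1{2r}]$, with $\int_\RR\phi=1$. It is entire, and $\phi(z)\ll(1+|z|)^{-B}e^{\pi|\im z|/r}$ for every $B$. Moving the line of integration upwards gives
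\[ \int_\RR\phi(t)\,\big(E_i(\tau,t+\sqrt{-1})-\Phi_UE_i(\tau)\big)\,f_i(\tau,t+\sqrt{-1})\,dt=0. \]
Therefore the holomorphic functions $\tilde f_i(\tau)=\int_\RR\phi(t)f_i(\tau,t+\sqrt{-1})\,dt$ satisfy $\sum(\Phi_UE_i)\tilde f_i=1$. They have the required growth.
\end{proof}

Let $M^{(s)}$ be the ideal of forms killed by $\Phi_U$ whenever $\dim U>s$. Then $M^{(0)}=S(\Gamma)$ and $M^{(g)}=M(\Gamma)$. The next lemma is classical \cite{BB,Kl}. We recall its proof because we will use it again for subgroups.

\begin{lem}\label{klingen}
For $1\leq s\leq g$, the injective map
\[ M^{(s)}/M^{(s-1)}\to\bigoplus_US(\Gamma_U) \]
is bijective in weights $m>2g$. Here $U$ runs over representatives of the finitely many $\Gamma$-orbits of isotropic subspaces of dimension $s$.
\end{lem}
\begin{proof}
For $\xi\in D_U$, sum $h(\cdot,\xi)^{-m}|_m\gamma^{-1}$ over $\Gamma$ modulo the subgroup acting trivially on $U^\perp/U$. This Poincar\'e--Eisenstein series converges absolutely for $m>2g$, by Godement's criterion. By \eqref{hbound} and dominated convergence, its boundary values can be computed term by term. The term of $\gamma$ contributes to $\Phi_{U'}$ only if $U'\subset\gamma U$.

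So the series lies in $M^{(s)}$, and its image is zero in all summands but that of $U$. There it is a nonzero multiple of the Poincar\'e series of the reproducing kernel of $D_U$ at $\xi$. These series span $S_m(\Gamma_U)$, because a cusp form orthogonal to all of them vanishes at every $\xi$.
\end{proof}

\subsection{Generators and relations of $M(\Gamma)$}
\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $F$ be any totally real field, let $g\geq1$, and let $\Gamma$ have finite index in $\Gamma(N)$ with $N\geq3$, or in $\Gamma_1(N)$ with $N\geq5$. Then $M(\Gamma)$ is generated in weight at most $Cg$, its ideal of relations is generated in weight at most $2Cg$, and its $p$-th syzygies are generated in weight at most $(p+1)Cg$ for every $p\geq 1$.
\end{thm}
\begin{proof}
Write $M=M(\Gamma)$. The B\'ezout system of Corollary \ref{levels} is also one for $\Gamma$. Put $m_0=k+4a+2g+2$, and choose the absolute constant $C$ so that $2m_0\leq Cg$.

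By Lemma \ref{descend}, Proposition \ref{cusp} applies to $S(\Gamma)$ and to every $S(\Gamma_U)$. For $m\geq(p+1)m_0$, the weight $m$ part of $H_p$ involves only forms of weight at least $m-(p+1)k>2g$. So Lemma \ref{klingen} and the long exact sequences of the filtration give
\begin{equation}\label{van} H_p(E;M)_m=0\qquad\text{for }m\geq(p+1)m_0. \end{equation}
For $p=0$ this says that $M_m=\sum E_iM_{m-k}$ for $m\geq m_0$. Thus a minimal sequence $x$ of homogeneous generators has all its weights at most $m_0$.

If a form $f$ of weight $w\leq m_0$ is appended to a sequence $E'$, there is an exact sequence
\[ H_p(E';M)_m\to H_p(E',f;M)_m\to H_{p-1}(E';M)_{m-w}. \]
Hence \eqref{van} also holds for the sequence $(E,x)$. Each $E_i$ lies in the ideal generated by $x$. A homogeneous change of basis therefore identifies the Koszul complex of $(E,x)$ with that of $(0,x)$. It follows that $H_p(x;M)=\Tor_p^A(M,\CC)$ is a direct summand of $H_p(E,x;M)$, and so it vanishes in weights $m\geq(p+1)m_0$.
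\end{proof}

By flat base change, the same bounds hold for forms with Fourier coefficients in a subfield of $\CC$, whenever these forms span $M(\Gamma)$.

\begin{cor}
For $\Gamma$ as in Theorem \ref{main}, there is an even $m\leq Cg$ such that $M_m(\Gamma)$ embeds the Baily--Borel compactification of $\Gamma\backslash\CH_g^d$ as a projectively normal variety.
\end{cor}
\begin{proof}
Let $m$ be the least multiple of $k$ with $m\geq m_0$. By \eqref{van}, $M_{(j+1)m}=M_mM_{jm}$ for all $j\geq1$. So the normal ring $\bigoplus_jM_{jm}$ is generated by $M_m$. Its Proj is the compactification.
\end{proof}

For Hilbert modular varieties of these levels, a bounded multiple of the log canonical bundle is therefore very ample on the Baily--Borel compactification, whatever the dimension.

\subsection{Shimura varieties of Hodge type}
Let $\mathbf H$ be a connected semisimple $\QQ$-subgroup of $\mathrm{Res}_{F/\QQ}\Sp_{2g}$. Suppose that an orbit $B\subset D$ of $\mathbf H(\RR)^+$ is a totally geodesic complex submanifold. For an arithmetic subgroup $\Gamma\subset\mathbf H(\RR)^+$, let $M(\Gamma,B)$ be the graded algebra of automorphic forms on $B$ for the powers of $J$. These are sections of the powers of the Hodge line bundle. The case $F=\QQ$ gives the connected Shimura varieties of Hodge type.

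\begin{thm}\label{hodge}
If $\Gamma$ has finite index in $\Gamma(N)\cap\mathbf H(\RR)^+$ with $N\geq3$, then the bounds of Theorem \ref{main} hold for $M(\Gamma,B)$, with the same constant $C$.
\end{thm}
\begin{proof}
Restrict to $B$ the B\'ezout system for $\Gamma(N)$. We check that the inputs to the proof of Theorem \ref{main} remain valid.

Move the origin into $B$. Then $B=D\cap L$ for a complex linear subspace $L$. At $Z\in B$, the invariant metric is given by the inverse of the operator
\[ X\mapsto(1-Z\bar Z)X(1-\bar ZZ). \]
This operator is a positive contraction with determinant $h(Z)^{g+1}$, and it preserves $L$, which is a Jordan subtriple \cite{Sa}. Its determinant on $L$ is thus at least $h(Z)^{g+1}$. So $h^s$ is integrable for the invariant measure of $B$ when $s\geq g+1$. The reproducing formula holds on $B$ with the same kernel and a new constant: at the origin it is the mean value property, and elsewhere it follows by invariance. Cusp forms on $B$ decrease rapidly, and Poincar\'e series of integrable holomorphic functions are cusp forms. Hence the proof of Proposition \ref{cusp} applies to $B$, with the same $m_0$.

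Each rational boundary component $B'$ of $B$ has the form $L\cap D_U$ for a unique isotropic $U\subset V$, and boundary values commute with restriction \cite{BB,Sa}. The component $B'$ is a totally geodesic complex submanifold of $D_U$, on which its stabilizer acts through a neat arithmetic group. Lemma \ref{descend} and restriction give a B\'ezout system on $B'$. So Proposition \ref{cusp} applies to $B'$ too.

Filter $M(\Gamma,B)$ by $\dim U$ as before. For $\xi\in B'$, the Poincar\'e--Eisenstein series over $\Gamma$ is a subseries of the one over $\Gamma(N)$. It therefore converges for $m>2g$, and the termwise computation of Lemma \ref{klingen} applies to it. This proves that lemma for $B$. Now \eqref{van} and its consequences follow as before.
\end{proof}

\subsection{The lower bound}
We use the theorem of Resnikoff and Freitag on singular weights \cite{Re,Fr}. It states that a Siegel modular form of weight $w<g/2$ on a congruence subgroup has nonzero Fourier coefficients only at matrices of rank at most $2w$.

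\begin{thm}\label{lower}
Let $F=\QQ$ and $N\geq1$. Every set of homogeneous generators of $M(\Gamma(N))$ contains a form of weight $m$ for each positive multiple $m$ of $4$ with $m\leq g/2$.
\end{thm}
\begin{proof}
Forms on $\Gamma(N)$ have expansions $\sum a(T)e^{\pi i\tr(TZ)/N}$, where $T$ runs over even positive semidefinite matrices. Let $L=D_{2m}^+$, an indecomposable even unimodular lattice of rank $2m$. Let $x\in L^g$ consist of a basis of $L$ followed by zeros. The theta series
\[ \vartheta(Z)=\sum_{y\in x+NL^g}e^{\pi i\tr(\mathrm{Gram}(y)Z)/N} \]
belongs to a dual coset of the even lattice $\sqrt N L$, which has level $N$. So it lies in $M_m(\Gamma(N))$ \cite[Chapter 1]{AZ}. Its coefficient at $T=\mathrm{Gram}(x)$ is positive.

Suppose that $\vartheta$ is a polynomial in forms of smaller weight. Then $T=T_1+T_2$, where the $T_i$ are even and positive semidefinite, $\rank T_i\leq2w_i$, and $w_1,w_2$ are positive with sum $m$. Both $T_i$ are supported in the upper left block of size $2m$, so they define forms on $L$. Since $T$ has rank $2m$, we have $\rank T_i=2w_i$.

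Let $L_i$ be the integral lattice obtained from $(L,T_i)$ by dividing out the radical. Then $L$ embeds isometrically in $L_1\oplus L_2$ with finite index. As $L$ is unimodular, the index is $1$. This contradicts the indecomposability of $L$.
\end{proof}

\begin{rem}\label{levelone}
Theorem \ref{main} fails in level one, already for $g=1$. Let $r\geq5$ be prime, $t=2\cos(2\pi/r)$ and $F=\QQ(t)$. At the fixed point of $\left(\begin{smallmatrix}0&-1\\1&t\end{smallmatrix}\right)$ in $\CH_1^d$, the factor of automorphy is
\[ \prod_{j=1}^{(r-1)/2}e^{2\pi ij/r}=e^{2\pi i(r^2-1)/(8r)}, \]
a primitive $r$-th root of unity. Every form for $SL_2(\CO)$ of weight prime to $r$ vanishes at this point, but some form of positive weight does not. So the generating weight is at least $r=2d+1$.
\end{rem}

\end{document}
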